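# On the Boltzmann–Grad Limit for Non-spherical Hard Particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the theorems of Lanford and of Illner and Pulvirenti from hard spheres to hard convex particles of arbitrary shape, in every dimension $d\ge2$. We also prove that, unless the particles are balls, the kinetic equation obtained in the limit is not the Boltzmann–Curtiss equation.

## 1. Introduction

Molecules are not spheres, and the simplest mechanical model which recognises this is a gas of hard convex bodies. Saint-Raymond and Wilkinson [21] proposed to extend the mathematical theory of the Boltzmann equation to such gases. They constructed scattering maps for two planar particles and, under a symmetry hypothesis, characterised their collision invariants. Wilkinson [26] removed that hypothesis for invariants of class $C^1$. Behind these works lies a more basic question: does a dilute gas of non-spherical hard particles obey a kinetic equation, and if so, which one?

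In this article we derive such an equation from the laws of rigid body mechanics. Two phenomena, both absent for spheres, determine its form. First, a particle of size $\varepsilon$ whose rotational and translational energies are comparable spins at angular speed of order $1/\varepsilon$, so its orientation must be averaged out. Second, two spinning bodies may strike each other several times before they separate. This *chattering* takes place on the scale of the particles, and does not become rare as the gas is diluted.

### 1.1. The Boltzmann–Curtiss Equation and Earlier Work

The classical kinetic model for hard convex molecules is due to Curtiss [6]; see [10] for a recent formal derivation. In our scaling it reads

$$
\partial_th+v\cdot\nabla_xh+\varepsilon^{-1}\mathcal Ah=Q_{\mathrm C}(h,h).\tag{1.1}
$$

Here $\mathcal A$ generates free rotation. The operator $Q_{\mathrm C}$, recalled in Section 3, is built from the scattering map of a single impact, and treats the particles as independent before *every* impact. Chemical physicists have long known that this neglects chattering [2, 5], and formal kinetic equations based on complete two-body scattering go back at least to Taxman [22].

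For hard spheres, the Boltzmann equation was derived by Lanford [15] for short times, and by Illner and Pulvirenti [12] for all times in the case of a rare cloud in vacuum. Short-range radial potentials are treated in [13, 11, 20]. Deng, Hani and Ma [7] reached the whole lifespan of a regular solution for hard spheres, and this has recently been extended to radial potentials [8, 17]. All these theorems concern spherically symmetric interactions. One convex body in a bath of spheres is studied in [3].

To our knowledge, no kinetic equation has been rigorously derived for a gas of non-spherical hard particles, on any time interval. Even the dynamics is delicate, since there are initial data from which the motion cannot be continued [18, 24].

### 1.2. Informal Statements of Main Results

We use the usual frictionless law of impact, called canonical in [26]. Other conservative laws exist [25], and we do not consider them.

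**Theorem 1.1.** *Consider about $\varepsilon^{1-d}$ congruent convex particles of size $\varepsilon$ in $\mathbb R^d$, initially independent apart from exclusion. As $\varepsilon\to0$, chaos propagates and the one-particle density converges to the solution of*

$$
\partial_tf+v\cdot\nabla_xf=Q(f,f).\tag{1.2}
$$

*The operator $Q$ is built from complete chattering sequences and averaged over free rotation. Convergence holds for a short time for large data, and for all times for small data.*

We assume no smoothness, strict convexity or symmetry. Ellipsoids, spherocylinders and polytopes are all covered, and so are some non-convex shapes, such as a dumbbell of two overlapping equal balls.

**Theorem 1.2.** *Unless the particles are balls centred at their centres of mass, the Boltzmann–Curtiss equation does not describe the gas in this limit. It gives the wrong rate of exchange between rotational and translational energy.*

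The precise versions are Theorems 4.1 and 4.2. We obtain no rate of convergence, and for large data we do not reach the long times known for spheres [7].

### 1.3. Structure of the Article

In Section 2 we construct the dynamics for almost all initial data. In Section 3 we study two particles and define $Q$. Section 4 contains the precise statements.

In Section 5 we expand observables in the number of particles and bound the expansion. The global argument of [12] rests on the monotonicity of $\sum|x_i-tv_i|^2$, which fails when spin can be converted into translation. We use the dispersion of the centres of mass of clusters instead.

In Section 6 we pass to the limit. The two-body scattering is known only as a measure-preserving map, so we exclude recollisions by an ergodic argument. Section 7 contains the comparison with (1.1).

## 2. Dynamics of Hard Particles

### 2.1. Free Motion

Fix $d\ge2$. A *reference particle* is a compact set $\mathsf P\subset\{|y|<1/2\}$ of unit mass, with centre of mass at the origin. We require it to be star-shaped with respect to every point of a closed ball $\mathbb B_r$ centred at the origin, with $r>0$. Up to scale, every homogeneous convex body qualifies. The mass distribution $\mathsf m$ defines the inertia form $|\Omega|^2=\int|\Omega y|^2\,d\mathsf m(y)$ on $\mathfrak{so}(d)$, which we assume positive definite.

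The state of a particle is $z=(x,\xi)\in\mathcal M:=\mathbb R^d\times\mathcal V$, where

$$
\xi=(v,R,\Omega)\in\mathcal V:=\mathbb R^d\times\mathrm{SO}(d)\times\mathfrak{so}(d),\qquad|\xi|^2:=|v|^2+|\Omega|^2 .
$$

The particle occupies $x+\varepsilon R\mathsf P$, and has velocity $v$ and body angular velocity $\Omega/\varepsilon$. Its kinetic energy is thus $\frac12|\xi|^2$. Free motion is given by

$$
\Phi_t(x,\xi)=(x+tv,\Psi_{t/\varepsilon}\xi),
$$

where $\Psi_t$ fixes $v$ and moves $(R,\Omega)$ by Euler's equations, that is, by the geodesic flow of the inertia metric. The flow $\Psi$ preserves $|\xi|$ and the measure $d\xi=dv\,dR\,d\Omega$, which we call Lebesgue measure.

A function is *invariant* if it is unchanged by $\Psi$ in each of its $\xi$-arguments. We write $\Pi$ for the projection onto invariant functions on $\mathcal V$, given by the time average along $\Psi$. For $d=2$ it is the average over the orientation. For $d=3$, all functions of velocity, angular momentum and rotational energy are invariant.

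**Lemma 2.1.** *If $\Gamma\in L^2(\mathcal V^2)$ is unchanged by the flow $\Psi_t\times\Psi_t$, then $\Gamma=(\Pi\otimes\Pi)\Gamma$.*

*Proof.* We use homogeneity, in the spirit of [14]. The dilation $\Omega\mapsto c\Omega$ conjugates $\Psi_t$ to $\Psi_{ct}$. A non-zero eigenfrequency of $\Psi$ would therefore produce uncountably many orthogonal eigenfunctions in $L^2(\mathcal V)$, which is impossible.

Now $\Gamma$ is the kernel of a Hilbert–Schmidt operator. Its singular subspaces for non-zero singular values are finite-dimensional and stable under $\Psi$. They are spanned by eigenfunctions, hence by invariant functions. ∎

### 2.2. Contact Configurations and the Scattering Map

Bars denote the variables of a second particle. Set $y=(\bar x-x)/\varepsilon$ and $u=\bar v-v$. The particles meet exactly when $y\in E:=R\mathsf P-\bar R\mathsf P$, that is, when $g\le1$, where

$$
g(y,R,\bar R):=\inf\{\lambda>0:y\in\lambda E\}.
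$$

Star-shapedness gives $E+\lambda\mathbb B_{2r}\subset(1+\lambda)E$ for all $\lambda>0$. Hence $g$ is locally Lipschitz in all its variables. The contact set $\{g=1\}$ is the graph $y=\rho(e,R,\bar R)e$ over $e\in\mathbb S^{d-1}$, with $\rho$ Lipschitz and $2r\le\rho<1$.

We call $W=(e,\xi,\bar\xi)$ a *contact state*. Where $\rho$ is differentiable, let $\dot g$ be the derivative of $g$ at $W$ along free motion with $\varepsilon=1$, and set

$$
B(W):=\rho^d\dot g=N\cdot(v,\Omega,\bar v,\bar\Omega),\qquad N=(-N_0,N_1,N_0,N_2).
$$

The vector $N=N(e,R,\bar R)$ is $\rho^d$ times the gradient of $g$ in the kinetic energy metric. It is bounded, and $y\cdot N_0=\rho^d>0$ because $g$ is homogeneous in $y$. In particular, $B\neq0$ almost everywhere and $|B|\le C(|\xi|+|\bar\xi|)$.

The *scattering map* $\sigma$ fixes positions and orientations, and reflects velocities:

$$
(v',\Omega',\bar v',\bar\Omega')=(v,\Omega,\bar v,\bar\Omega)-2B\,\frac{N}{|N|^2}.\tag{2.1}
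$$

It reverses the sign of $B$ and conserves energy. It also conserves linear and angular momentum, since $g$ is unchanged by rigid motions of the pair. For smooth strictly convex particles, (2.1) is the reflection in the collision normal considered in [21].

### 2.3. Construction of the Flow

For $k$ particles, let $g_{ij}$ be the function $g$ of the pair $(i,j)$, and let

$$
\mathcal D_k=\{Z\in\mathcal M^k:g_{ij}>1\text{ for all }i\ne j\}.
$$

On $\{g_{ij}=1\}$ we use the coordinates $e$, $\xi_j$ and $(z_l)_{l\ne j}$, and the *flux measure*

$$
d\nu=\varepsilon^{d-1}|B|\,de\,d\xi_j\prod_{l\ne j}dz_l .
$$

Let $\Sigma_{ij}^\pm$ be the part of $\{g_{ij}=1\}$ on which $B$ is defined, $\pm B>0$, and all other pairs are disjoint. Put $\Sigma^\pm=\bigcup_{i<j}\Sigma_{ij}^\pm$.

A trajectory is *regular* if it is defined for all real times and moves freely in $\mathcal D_k$, except at a locally finite set of *impacts*, where it jumps from some $W\in\Sigma^-$ to $\sigma W\in\Sigma^+$. A map is *non-singular* if preimages of null sets are null. The next result extends Alexander's theorem [1], by a flux argument of the kind used in [16].

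**Proposition 2.2.** *Almost every $Z\in\mathcal D_k$, and $\nu$-almost every point of $\Sigma^\pm$, lies on a regular trajectory. The resulting flow $T_t$ preserves Lebesgue measure. For measurable $h\ge0$,*

$$
\int_{\mathcal D_k}\sum_{\text{impact times }\tau}h(\tau,T_{\tau-}Z)\,dZ=\int_{\mathbb R}\int_{\Sigma^-}h(\tau,W)\,d\nu(W)\,d\tau .\tag{2.2}
$$

*In particular, $(\tau,W)\mapsto T_{-\tau}W$ is non-singular.*

*Proof.* Write $x_j=x_i+\varepsilon\lambda\rho e$, so that $\lambda=g_{ij}$ and $dx_j=\varepsilon^d\lambda^{d-1}\rho^d\,d\lambda\,de$. Along free motion, $\lambda$ has derivative $\dot g/\varepsilon$. Since $\Phi$ preserves volume, the locally Lipschitz map $(\tau,W)\mapsto\Phi_{-\tau}W$ has Jacobian $\varepsilon^{d-1}|B|$. The area formula gives

$$
\int_{\mathcal M^k}\sum_{\tau:\,g_{ij}(\Phi_\tau Z)=1}h(\tau,\Phi_\tau Z)\,dZ=\int_{\mathbb R}\int_{\{g_{ij}=1\}}h\,d\nu\,d\tau .\tag{2.3}
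$$

The measure $\nu$ is finite on bounded sets. It gives no mass to the points where $B$ is undefined or zero, or where a second pair is in contact. So almost every free trajectory has a locally finite set of contacts, each transversal and involving one pair only.

The intervals which such a trajectory spends in $\mathcal D_k$ begin on $\Sigma^+$ and end on $\Sigma^-$. Count the bounded ones in (2.3), once by their initial points and once by their final points. This shows that free flight from $\mathbb R\times\Sigma^+$ to $\mathbb R\times\Sigma^-$ preserves $d\tau\,d\nu$. Likewise, free flight from $\mathcal D_k$ at a fixed time to the next or previous contact carries Lebesgue measure to $d\tau\,d\nu$ on its image. These maps are injective, and $\sigma$ preserves $\nu$.

Consequently the map $\iota_n$, which sends $Z$ to the time and state of its $n$-th impact after time $0$, is defined up to null sets, injective and measure-preserving. The images of the $\iota_n$ are disjoint, because the past can be reconstructed from $(\tau,W)$. This proves the inequality $\le$ in (2.2) for $\tau>0$.

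If $Z$ ranges over a bounded set, then by conservation of energy its impacts with $\tau\le t$ lie in a bounded set. Their number has finite integral, so it is finite almost everywhere. Thus $T_t$ is defined almost everywhere, injective and measure-preserving. The same holds for negative times, so $T_t$ is a bijection up to null sets.

Finally, almost every $(\tau,W)$ is reached by free flight from a point of $\mathcal D_k$ at an earlier rational time. By (2.3), for almost every $(\tau,W)$ that point lies on a regular trajectory. Hence almost every $(\tau,W)$ is counted on the left of (2.2), and equality holds. ∎

## 3. Scattering of Two Particles and the Collision Operator

In this section $k=2$ and $\varepsilon=1$, and we use the variables $(y,\xi,\bar\xi)$. A state with $y=m\in\mathbb S^{d-1}$ is an *entry state* if $m\cdot u<0$, and an *exit state* if $m\cdot u>0$. Both carry the measure $|m\cdot u|\,dm\,d\xi\,d\bar\xi$. We write $a_\pm=\max(\pm a,0)$.

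### 3.1. Complete Passages

**Lemma 3.1.** *Almost every trajectory which meets $\{|y|\le1\}$ does so in one bounded time interval, called its passage. The map from entry state to exit state is a measure-preserving bijection, up to null sets. Moreover, for $h\ge0$,*

$$
\int h(W)B_-(W)\,dW=\int(m\cdot u)_-\sum_{W}h(W)\;dm\,d\xi\,d\bar\xi,\tag{3.1}
$$

*where the sum runs over the incoming contact states of the passage.*

*Proof.* The quantity $y\cdot u$ has derivative $|u|^2$ in free flight. At an impact it increases by $4|B|\,y\cdot N_0/|N|^2>0$.

Let $\mathcal T$ be the set of states, with energy below a fixed bound, which remain in $\{|y|\le1\}$ for all positive times. It has finite measure and $T_1\mathcal T\subset\mathcal T$, so $T_1\mathcal T=\mathcal T$ up to a null set. Therefore $(y\cdot u)\circ T_1-y\cdot u$ has integral zero over $\mathcal T$. This function is positive almost everywhere, so $\mathcal T$ is null. The same holds for negative times. Outside the ball the motion is free, so a trajectory which leaves never returns.

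Parametrise the trajectories meeting the ball by their time and state of entry. Lebesgue measure becomes $d\tau\,|m\cdot u|\,dm\,d\xi\,d\bar\xi$, and the same is true with exit in place of entry. Comparing the two descriptions proves the second assertion. Comparing the first with (2.2) proves (3.1). ∎

**Definition 3.2.** For an exit state $(m,\xi,\bar\xi)$, let $\xi^{\rm in},\bar\xi^{\rm in}$ be the states of the particles on entry. For invariant $f$ and $h$, set

$$
Q(f,h)(\xi):=\Pi\int_{\mathbb S^{d-1}\times\mathcal V}(m\cdot u)_+\big[f(\xi^{\rm in})h(\bar\xi^{\rm in})-f(\xi)h(\bar\xi)\big]\,dm\,d\bar\xi .
$$

By Lemma 3.1, for invariant $\varphi$ we have

$$
\int\varphi\,Q(f,h)\,d\xi=\int(m\cdot u)_-\,f(\xi)h(\bar\xi)\big[\varphi(\xi^{\rm out})-\varphi(\xi)\big]\,dm\,d\xi\,d\bar\xi,\tag{3.2}
$$

where $\xi^{\rm out}$ is the state of the first particle on exit. In particular,

$$
\|Q(f,h)\|_{L^1(\mathcal V)}\le C\int|u|\,|f(\xi)h(\bar\xi)|\,d\xi\,d\bar\xi.\tag{3.3}
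$$

**Remark 3.3.** Symmetrising (3.2) shows that $Q$ conserves mass, momentum and energy. Taking $\varphi=\log f$ and using $\log a\le a-1$ together with Lemma 3.1 gives the $H$-theorem $\int Q(f,f)\log f\le0$, whenever the integrals converge.

The Curtiss operator, by contrast, uses the single impact (2.1):

$$
Q_{\mathrm C}(h,h)(\xi):=\int\big[B_+\,h(\xi')h(\bar\xi')-B_-\,h(\xi)h(\bar\xi)\big]\,de\,d\bar\xi .
$$

### 3.2. An Operator Counting Single Impacts

The particle system will first lead us to another operator, which counts every impact but assumes independence only before the passage.

Let $W$ be a contact state, and follow its trajectory back to a time $-L$ preceding the passage. Put $\xi^\infty(W)=\Psi_L\xi(-L)$ and $\bar\xi^\infty(W)=\Psi_L\bar\xi(-L)$. These do not depend on $L$. For $\theta\in[0,1]$, define

$$
W_\theta=(e,\Psi_\theta\xi,\bar\xi),\qquad\xi^\flat=\Psi_{-\theta}\,\xi^\infty(W_\theta),\qquad\bar\xi^\flat=\Psi_{-\theta}\,\bar\xi^\infty(W_\theta),
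$$

and

$$
\widetilde Q(f,h)(\xi):=\int_0^1\!\!\int B(W_\theta)\,f(\xi^\flat)h(\bar\xi^\flat)\,de\,d\bar\xi\,d\theta .
$$

The average over $\theta$ is there to ensure the first assertion below.

**Lemma 3.4.** *The map $(\theta,e,\xi,\bar\xi)\mapsto(\xi^\flat,\bar\xi^\flat)$ is non-singular and conserves $|\xi|^2+|\bar\xi|^2$. If $f,h$ are invariant and bounded by a Gaussian, then $\Pi\widetilde Q(f,h)=Q(f,h)$.*

*Proof.* Restrict to the set where a given integer $L$ is admissible. There $(\xi^\flat,\bar\xi^\flat)$ is the image under $\Psi_L\times\Psi_L$ of the $\mathcal V^2$-component of $T_{-\theta-L}W_\theta$. Proposition 2.2 gives non-singularity, and conservation of energy is clear.

For bounded invariant $\varphi$,

$$
\int\varphi\,\widetilde Q(f,h)=\int B\,\varphi(\xi)f(\xi^\infty)h(\bar\xi^\infty)\,dW=\int B_-\,[\varphi(\xi')-\varphi(\xi)]\,f(\xi^\infty)h(\bar\xi^\infty)\,dW,
$$

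where we changed variables by $\sigma$ on $\{B>0\}$. Now apply (3.1). By invariance, $f(\xi^\infty)h(\bar\xi^\infty)$ is the value of $f\otimes h$ on entry, and $\varphi$ is constant between impacts. The sum over the impacts of a passage therefore telescopes to the integrand of (3.2). ∎

## 4. Precise Statements

Let $0<\varepsilon\le1$ and $\mu=\varepsilon^{1-d}$. Let $f_0$ be continuous on $\mathcal M$, with

$$
0\le f_0(x,\xi)\le Ae^{-\beta(|x|^2+|\xi|^2)}\tag{4.1}
$$

for some $A,\beta>0$. The initial configuration is a Poisson process of intensity $\mu f_0$, conditioned on the particles being disjoint. It is almost surely finite, and evolves by Proposition 2.2. The correlation functions $F_s^\varepsilon$ are defined by

$$
\int\varphi\,F_s^\varepsilon(t)=\mu^{-s}\,\mathbb E\sum_{i_1,\dots,i_s\ \rm distinct}\varphi\big(z_{i_1}(t),\dots,z_{i_s}(t)\big).
$$

From the definition of the ensemble, $F^\varepsilon_s(0,Z)$ equals $f_0^{\otimes s}\mathbf 1_{\mathcal D_s}(Z)$ times the probability that no particle of the initial configuration meets those of $Z$. Since $\mu\varepsilon^d=\varepsilon$, a union bound gives

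$$
(1-CAs\varepsilon)\,f_0^{\otimes s}\mathbf 1_{\mathcal D_s}\le F_s^\varepsilon(0)\le f_0^{\otimes s}\mathbf 1_{\mathcal D_s}.\tag{4.2}
$$

We set $S_th(x,\xi)=h(x-tv,\xi)$ and $S_t^\varepsilon h=h\circ\Phi_{-t}$, and

$$
\|h\|_\eta:=\Big\|\int e^{\eta|\xi|^2}|h(\cdot,\xi)|\,d\xi\Big\|_{L^1\cap L^\infty(\mathbb R^d)} .
$$

A *solution* of (1.2) is an invariant function $f$, with $\sup_t\|f(t)\|_\eta<\infty$ for some $\eta>0$, such that

$$
f(t)=S_tf(0)+\int_0^tS_{t-\tau}Q(f,f)(\tau)\,d\tau .
$$

Solutions of (1.1) are defined in the same way with $S^\varepsilon$ and $Q_{\mathrm C}$, without requiring invariance.

**Theorem 4.1 (Boltzmann–Grad limit).** *There is $c_0>0$, depending only on $d$, $\beta$ and the reference particle, with the following property. Suppose that (4.1) holds and that $t_*\in(0,\infty]$ satisfies*

$$
A\min(t_*,1)\le c_0 .
$$

*Then (1.2) has a unique solution $f$ on $[0,t_*)$ with $f(0)=\Pi f_0$, and $f\ge0$. For every $t<t_*$ and $s\ge1$, the following hold as $\varepsilon\to0$.*

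1. *For every bounded invariant $\varphi$ on $\mathcal M^s$, we have $\int\varphi F_s^\varepsilon(t)\to\int\varphi f(t)^{\otimes s}$.*
2. *For every bounded invariant $\varphi$ on $\mathcal M$, we have $\mu^{-1}\sum_i\varphi(z_i(t))\to\int\varphi f(t)$ in mean square.*
3. *If $f_0$ is invariant, then $F_s^\varepsilon(t)\to f(t)^{\otimes s}$ in $L^1(\mathcal M^s)$.*

For $\Theta>0$, let $M_\Theta$ be the probability density on $\mathcal V$ proportional to $\exp(-|v|^2/2\Theta-|\Omega|^2/2)$.

**Theorem 4.2 (Failure of the Boltzmann–Curtiss equation).** *Suppose that $\mathsf P$ is not a ball centred at the origin. The following holds for all $\Theta>0$ outside a set with no accumulation point in $[0,\infty)$.*

*Let $f_0=\alpha(x)M_\Theta(\xi)$, where $\alpha\geq0$ is continuous, compactly supported and not identically zero. Let $h^\varepsilon$ be solutions of (1.1) with datum $f_0$ on a common time interval, uniformly bounded in some norm $\|\cdot\|_\eta$. Then there is $c>0$ such that, for all small $t>0$,*

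$$
\liminf_{\varepsilon\to0}\Big|\int|v|^2\big(F_1^\varepsilon(t)-h^\varepsilon(t)\big)\,dz\Big|\ge ct .
$$

*The same is true with $h^\varepsilon$ replaced by a solution of the averaged equation $\partial_th+v\cdot\nabla_xh=\Pi Q_{\mathrm C}(h,h)$.*

Such families $h^\varepsilon$ exist for a short time by the standard fixed point argument with time-dependent Gaussian weights (as in [23]). That argument uses only conservation of energy and the bound on $B$. Note that $\Theta$ may be taken arbitrarily close to the equilibrium value $1$.

## 5. Expansion of Observables and Uniform Bounds

### 5.1. The Expansion

Fix $s$ and a bounded symmetric function $\varphi$ on $\mathcal M^s$. For $Z\in\mathcal D_k$, let $O_t(Z)$ be the sum of $\varphi(z_{i_1}(t),\dots,z_{i_s}(t))$ over $s$-tuples of distinct indices, where $Z$ evolves in isolation. Write $Z_I$ for the subconfiguration with indices in $I$, and set

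$$
\Delta_t(Z)=\sum_{I\subset\{1,\dots,k\}}(-1)^{k-|I|}\,O_t(Z_I).
$$

Then $O_t(Z)=\sum_I\Delta_t(Z_I)$. Taking expectations,

$$
F_s^\varepsilon(t)=\sum_{n\ge0}F_{s,n}^\varepsilon(t),\qquad\langle F_{s,n}^\varepsilon(t),\varphi\rangle:=\frac{\mu^n}{(s+n)!}\int F^\varepsilon_{s+n}(0)\,\Delta_t .\tag{5.1}
$$

For fixed $\varepsilon$ the series converges absolutely, because $|\Delta_t|\le2^kk^s\|\varphi\|_\infty$. We need bounds independent of $\varepsilon$.

**Proposition 5.1.** *If $c_0$ is small enough, then for $t<t_*$,*

$$
|\langle F_{s,n}^\varepsilon(t),\varphi\rangle|\le C_{s,A}\,(1+n)^{2s}\,2^{-n}\,\|\varphi\|_\infty .\tag{5.2}
$$

*If $s=1$ and in addition $|\varphi|\le\chi(x)e^{\beta|\xi|^2/4}$, then*

$$
|\langle F_{1,n}^\varepsilon(t),\varphi\rangle|\le C_A\,(1+n)^{1+d/2}\,2^{-n}\min(\|\chi\|_{L^1},\|\chi\|_{L^\infty}).\tag{5.3}
$$

### 5.2. Diagrams

We use a cluster expansion on trajectories, as was done for spheres in [4]. Fix $Z\in\mathcal D_k$ such that all its subconfigurations have regular trajectories.

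A *block* is a non-empty set $\lambda$ of indices, which evolves in isolation. It is *connected at time $t$* if its impacts in $[0,t]$ form a connected graph on $\lambda$. We write $\lambda\sim\lambda'$ if a particle of $\lambda$ meets a particle of $\lambda'$ during $[0,t]$.

A *diagram* is a partition of the indices into blocks, together with a tree whose vertices are the blocks. It is *complete at time $t$* if every block is connected and $\lambda\sim\lambda'$ for every edge $\{\lambda,\lambda'\}$. Let $\mathcal N_t(Z)$ be the number of complete diagrams, and set $\mathcal N_t=0$ outside $\mathcal D_k$.

**Lemma 5.2.** *For almost every $Z\in\mathcal D_k$,*

$$
|\Delta_t(Z)|\le k^s\|\varphi\|_\infty\sum_{j\le s}\ \sum_{\{I_1,\dots,I_j\}}\ \prod_{l=1}^j\mathcal N_t(Z_{I_l}),
$$

*where the inner sum is over partitions of the indices. If $s=1$, then $|\Delta_t(Z)|$ is at most the sum over complete diagrams of $\sum_i|\varphi(z_i(t))|$, with each block evolving in isolation.*

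*Proof.* Every set of indices has exactly one partition into connected blocks no two of which meet, namely the components of its impact graph. Therefore

$$
O_t(Z)=\sum_{\text{partitions into connected blocks}}\ \prod_{\{\lambda,\lambda'\}}(1-\mathbf 1_{\lambda\sim\lambda'})\sum_{i_1,\dots,i_s}\varphi\big(z_{i_1}(t),\dots,z_{i_s}(t)\big),
$$

where the blocks evolve in isolation. Expand the product as a sum over graphs on the blocks. Let $I$ be the union of those components of the graph which contain one of $i_1,\dots,i_s$. The sum over partitions and graphs on the complement of $I$ equals $1$, again by uniqueness of the partition.

By Möbius inversion, $\Delta_t(Z)$ is thus the part of the expanded sum in which every component contains one of $i_1,\dots,i_s$. It remains to apply Penrose's inequality [19] to each component. This states that, for numbers $a_{\mathsf e}\in\{0,1\}$ attached to the edges of a finite complete graph,

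$$
\Big|\sum_{G\text{ connected, spanning}}\ \prod_{\mathsf e\in G}(-a_{\mathsf e})\Big|\le\sum_{G\text{ spanning tree}}\ \prod_{\mathsf e\in G}a_{\mathsf e}.\qquad∎
$$

### 5.3. A Dispersive Estimate

Let $\gamma$ be the probability density on $\mathcal M$ proportional to $e^{-\beta(|x|^2+|\xi|^2)/2}$. For $k$ particles, let $X$ and $V$ be the mean position and the mean velocity. Under $\gamma^{\otimes k}$ these are independent centred Gaussians of covariance $(\beta k)^{-1}\mathrm{Id}$. They are independent of the *relative variables* $(x_i-X,v_i-V,R_i,\Omega_i)_i$. Put

$$
H=\sum_i|\xi_i|^2,\qquad\widehat H=H-k|V|^2,\qquad\omega_k=\exp\Big(-4\sqrt{(k-1)\widehat H}\Big).
$$

By Galilean invariance, $\mathcal N_t$ and $\omega_k$ depend only on the relative variables. Finally, set

$$
c_k(t)=\frac{\mu^{k-1}}{k!}\int\mathcal N_t\,\omega_k\,\gamma^{\otimes k},\qquad\ell(t)=\int_0^t(1+\tau)^{-d}\,d\tau\le\min(t,1).
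$$

**Lemma 5.3.** *There is $C_1$, independent of $\varepsilon$, $k$ and $t$, such that $c_k(t)\le(C_1\ell(t))^{k-1}k^{-3-d/2}$.*

*Proof.* We have $c_1=1$. Let $k\ge2$, and let $\tau>0$ be the first time at which a given diagram is complete. There are two cases.

- The two blocks of some edge first meet at time $\tau$. We delete this edge.
- Some block becomes connected at time $\tau$, through an impact joining two connected parts. Up to time $\tau$ these parts evolve in isolation. We split the block into these two parts, and attach each edge at the block to a part which the other end of the edge has met.

In both cases we obtain two diagrams, on complementary sets $I_1,I_2$, which are complete at time $\tau$. We also obtain particles $i\in I_1$ and $j\in I_2$ with $g_{ij}(\tau)=1$. The original diagram is determined by these data and by the case. Let $a=|I_1|\le b=|I_2|$.

Fix the two diagrams and the relative variables of $I_1$ and of $I_2$. Whether the diagrams are complete at time $\tau$ is then determined. Moreover,

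$$
x_j(\tau)-x_i(\tau)=Y+\tau U+\zeta_{ij}(\tau),
$$

where $\zeta_{ij}$ is a fixed Lipschitz curve, and $Y,U$ are independent centred Gaussians with covariance comparable to $a^{-1}\mathrm{Id}$. Denote their common density by $\mathsf n$. Contact at time $\tau$ means that

$$
Y=\varepsilon\rho\big(e,R_i(\tau),R_j(\tau)\big)e-\tau U-\zeta_{ij}(\tau)\quad\text{for some }e\in\mathbb S^{d-1}.
$$

As a function of $(\tau,e)$, the right-hand side has Jacobian at most $C\varepsilon^{d-1}(|U|+|\dot\zeta_{ij}|+|\Omega_i|+|\Omega_j|)$. Convolution of Gaussians gives

$$
\sup_{p\in\mathbb R^d}\int(1+|U|)\,\mathsf n(p-\tau U)\,\mathsf n(U)\,dU\le Ca^{d/2}(1+\tau)^{-d}.
$$

The values $\widehat H_1,\widehat H_2$ of $\widehat H$ for the two groups are conserved. By the area formula and the Cauchy–Schwarz inequality, the expected number of contacts between the groups in $d\tau$ is at most

$$
C\varepsilon^{d-1}a^{d/2}(1+\tau)^{-d}\,ab\,\Big(1+\sqrt{\widehat H_1/a}+\sqrt{\widehat H_2/b}\Big)\,d\tau .\tag{5.4}
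$$

The weights absorb the last factor. Indeed $\widehat H\ge\widehat H_1+\widehat H_2$, so

$$
\sqrt{(k-1)\widehat H}\ge\sqrt{(a-\tfrac12)\widehat H_1}+\sqrt{(b-\tfrac12)\widehat H_2}.
$$

Since $\sqrt{a-1/2}-\sqrt{a-1}\ge1/(4\sqrt a)$, and likewise for $b$, it follows that

$$
\omega_k\le\omega_a\,\omega_b\exp\Big(-\sqrt{\widehat H_1/a}-\sqrt{\widehat H_2/b}\Big).
$$

Multiply (5.4) by this bound, sum over the diagrams and the sets $I_1$, and integrate over the relative variables. As $\mu\varepsilon^{d-1}=1$, we obtain

$$
c_k(t)\le C\sum_{a+b=k,\ a\le b}a^{1+d/2}\,b\int_0^t\ell'(\tau)\,c_a(\tau)c_b(\tau)\,d\tau .
$$

Put $p=3+d/2$. By induction, the right-hand side is at most

$$
C\,C_1^{k-2}\,\frac{\ell(t)^{k-1}}{k-1}\,\Big(\frac k2\Big)^{1-p}\sum_{a\ge1}a^{-2}.
$$

This is at most $(C_1\ell(t))^{k-1}k^{-p}$ if $C_1$ is large enough. ∎

*Proof of Proposition 5.1.* Since $4\sqrt{kH}\le\beta H/4+16k/\beta$, assumption (4.1) gives

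$$
f_0^{\otimes k}e^{\beta H/4}\le(C_2A)^k\,\omega_k\,\gamma^{\otimes k}.
$$

Take $c_0=1/(2C_1C_2)$. By Lemma 5.3,

$$
\frac{\mu^{k-1}}{k!}\int f_0^{\otimes k}e^{\beta H/4}\,\mathcal N_t\le C_2A\,2^{1-k}.
$$

Insert this in the first bound of Lemma 5.2, using (4.2). A partition into $j\le s$ sets carries an extra factor $\mu^{j-s}\le1$, and there are at most $k^j$ choices of their sizes. This gives (5.2).

For (5.3), use the second bound of Lemma 5.2 and $|\varphi(z_i(t))|\le\chi(x_i(t))e^{\beta H/4}$. Integrate first in the mean position $X$, whose density is at most $Ck^{d/2}$. ∎

## 6. Passage to the Limit

In Sections 6.1–6.3 the integers $s,n$ and the finite time $t>0$ are fixed. No smallness is needed there.

### 6.1. Backward Histories

Choose $Z_s\in\mathcal M^s$ and times $t=t_0>t_1>\dots>t_n>t_{n+1}=0$. For $1\le l\le n$, choose a *parent* $i_l\le s+l-1$, a direction $e_l$ and a state $\xi_{s+l}\in\mathcal V$.

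The associated *history* starts from $Z_s$ at time $t$ and runs backwards under the flow. At time $t_l$, a particle with state $\xi_{s+l}$ is adjoined in contact with particle $i_l$, in the direction $e_l$. Let $W_l$ be the resulting contact state, let $Z(0)$ be the configuration reached at time $0$, and set

$$
\mathcal J^\varepsilon=\prod_{l=1}^nB(W_l)\;F^\varepsilon_{s+n}\big(0,Z(0)\big).
$$

We put $\mathcal J^\varepsilon=0$ if $Z_s\notin\mathcal D_s$, or if an adjoined particle meets a third one when it is adjoined.

Let $H=\sum_{j\le s+n}|\xi_j|^2$, computed from the parameters, and let $X_s$ denote the positions in $Z_s$. Conservation of energy gives

$$
|\mathcal J^\varepsilon|\le CH^{n/2}\exp\Big(-\beta H-\beta\big(|X_s|-t\sqrt H\big)_+^2\Big).\tag{6.1}
$$

The right-hand side is integrable in all the parameters and independent of $\varepsilon$.

The following is Lanford's series. We derive it through observables (compare [9]), which avoids taking traces of densities on the contact set.

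**Lemma 6.1.** *For almost every $Z_s$,*

$$
F_{s,n}^\varepsilon(t,Z_s)=\sum_{i_1,\dots,i_n}\int\mathcal J^\varepsilon\prod_{l=1}^ndt_l\,de_l\,d\xi_{s+l}.
$$

*Proof.* Let $Z\in\mathcal D_k$ with $k>s$, so that $\Delta_0(Z)=0$. For almost every $Z$, all subconfigurations of $T_\tau Z$ have regular trajectories for all rational $\tau$. The function $\tau\mapsto\Delta_{t-\tau}(T_\tau Z)$ is then constant between impacts.

At an impact of the pair $\{i,j\}$, only the terms indexed by sets containing exactly one of $i,j$ can jump. Let $Z^\pm$ be the configurations just after and just before the impact, and let $Z^\pm\setminus j$ denote the result of deleting particle $j$. Summing the jumps gives

$$
\Delta_t(Z)=\sum_{\text{impacts in }(0,t)}\ \sum_{\text{both orderings }(i,j)}\big[\Delta_{t-\tau}(Z^+\setminus j)-\Delta_{t-\tau}(Z^-\setminus j)\big].
$$

Integrate against a symmetric function $F$ with Gaussian decay. Apply (2.2), and change variables by $\sigma$ in the terms containing $Z^+$. By symmetry we may take $j=k$, at the cost of a factor $k$. Since $\mu\varepsilon^{d-1}=1$,

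$$
\frac{\mu}{k!}\int F\,\Delta_t=\frac1{(k-1)!}\int_0^t\!\!\int_{\mathcal D_{k-1}}(\mathcal C_\tau F)\,\Delta_{t-\tau}\,d\tau,
$$

where

$$
\mathcal C_\tau F=\sum_{i<k}\int B\;F(T_{-\tau}W)\,de\,d\xi_k .
$$

Here $W\in\Sigma_{ik}^+\cup\Sigma_{ik}^-$ is obtained by adjoining particle $k$ to particle $i$. By Proposition 2.2, $\mathcal C_\tau F$ is well defined for almost every $\tau$. It is again symmetric with Gaussian decay. Iterate from $k=s+n$ down to $k=s$, where $\Delta_\tau=s!\,\varphi\circ T_\tau$. ∎

### 6.2. Removal of Recollisions

Define $G_1^\varepsilon(t)=S_t^\varepsilon f_0$ and, for $k\ge2$,

$$
G_k^\varepsilon(t)=\sum_{a+b=k}\int_0^tS^\varepsilon_{t-\tau}\,\widetilde Q(G_a^\varepsilon,G_b^\varepsilon)(\tau)\,d\tau .\tag{6.2}
$$

By the Leibniz rule and iteration, the function

$$
P_{s,n}^\varepsilon(t):=\sum_{k_1+\dots+k_s=s+n}G^\varepsilon_{k_1}(t)\otimes\dots\otimes G^\varepsilon_{k_s}(t)
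$$

is given by a formula like that of Lemma 6.1, in terms of *point histories*.

A point history has additional parameters $\theta_l\in[0,1]$, and all its particles move freely between the times $t_l$. At time $t_l$ the new particle is placed at the centre of its parent. The two states $(\xi,\bar\xi)$ are then replaced by $(\xi^\flat,\bar\xi^\flat)$, computed with $\theta_l$ and $e_l$. The integrand $\widetilde{\mathcal J}^\varepsilon$ is the product of the factors $B(W_{\theta_l})$ and the value of $f_0^{\otimes(s+n)}$ at time $0$. It also satisfies (6.1). We call $[t_{l+1},t_l]$ *stage $l$*.

**Proposition 6.2.** *As $\varepsilon\to0$, we have $\|F_{s,n}^\varepsilon(t)-P_{s,n}^\varepsilon(t)\|_{L^1}\to0$.*

*Proof.* Fix the parents. In the true history, replace $t_l$ by $t_l+\varepsilon\theta_l$ and average over the $\theta_l$. We set the integrand to zero if the shifted times are not ordered in $(0,t)$. By (6.1), this changes $F^\varepsilon_{s,n}$ by $O(\varepsilon)$ in $L^1$.

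By dominated convergence, it suffices to show that $\mathcal J^\varepsilon-\widetilde{\mathcal J}^\varepsilon\to0$ in probability, for one law on the parameters which is equivalent to Lebesgue measure. We take $Z_s$ and the $\xi_{s+l}$ to be Gaussian, with Haar-distributed orientations. We take $e_l$, $\theta_l$ and the ratios $t_l/t_{l-1}$ to be uniform. All these variables are independent.

**Step 1: uniform absolute continuity.** Call a family of laws *controlled* if it is tight and uniformly absolutely continuous with respect to Lebesgue measure. This property is preserved by each of the following operations:

- applying $\Psi$ for arbitrary times;
- adjoining an independent variable with a fixed density;
- applying a fixed non-singular map.

By Lemma 3.4 and induction, the joint law of the $\mathcal V$-components of the point history, just before or just after any adjunction, is controlled. This holds uniformly in $\varepsilon$, and conditionally on the times.

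**Step 2: in the limit, the lines do not meet.** Call $X_s$, the times $t_l$ and the linear velocities at all stages the *slow variables*. They determine all positions in the point history, by continuous formulae. Their laws are tight, so consider any weak limit as $\varepsilon\to0$.

Let $x_i,v_i$ be the positions and velocities at the top $t_l$ of stage $l$. We claim that, almost surely under the limit law,

$$
x_i-x_j-\tau(v_i-v_j)\ne0\qquad\text{for all }i\ne j\text{ and }\tau>0.\tag{6.3}
$$

For $l=0$ this holds because $Z_s$ has a density and $d\ge2$. Assume it for stage $l-1$. Pairs which involve neither the parent $i=i_l$ nor the new particle inherit (6.3). The parent and the new particle start from the same point, and have distinct velocities by Step 1.

It remains to compare one of these two particles with another particle $j$. Let $p=x_i-x_j$ and $u=v_i-v_j$ at the top of stage $l-1$. Let $w$ be the new velocity of the chosen particle, minus the old velocity $v_i$. If (6.3) fails, then

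$$
p=(t_{l-1}-t_l+\tau)\,u+\tau w\qquad\text{for some }\tau>0.\tag{6.4}
$$

When $w=0$, this contradicts the induction hypothesis.

The vector $w$ is a fixed measurable function of $(\theta_l,e_l,\xi_i,\xi_{s+l})$, and does not involve $v_j$. So the event that $w\neq0$ and $u$ is parallel to $w$ is Lebesgue-null in the variables of Step 1. By that step, the laws of $(u,w)$ are uniformly absolutely continuous with respect to a fixed probability measure for which this event is null. The event is therefore null in the limit.

When $u$ and $w$ are linearly independent, (6.4) determines $t_l$ from $w$ and the earlier slow variables. As in [20], we use the time variable to exclude this. Here, however, $w$ depends on $t_l$ through the rapid rotation of the parent. We show that this dependence disappears in the limit.

Let $\chi$ be a bounded continuous function of the slow variables up to the top of stage $l-1$. Let $\psi$ be a bounded continuous function of $w$, and let $\kappa\in C[0,1]$. Denote by $\widehat\psi(\xi)$ the mean of $\psi(w)$ over $(\theta_l,e_l,\xi_{s+l})$ when the parent has state $\xi$. If $\xi_i$ is the state of the parent at the top of stage $l-1$, then

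$$
\mathbb E\big[\chi\,\kappa(t_l/t_{l-1})\,\psi(w)\big]=\mathbb E\Big[\chi\int_0^1\kappa(a)\,\widehat\psi\big(\Psi_{-(1-a)t_{l-1}/\varepsilon}\,\xi_i\big)\,da\Big].
$$

By the mean ergodic theorem, the inner integral converges in $L^1_{\rm loc}(d\xi_i)$ to $(\int\kappa)\,\Pi\widehat\psi$. By Step 1, the expectation equals $(\int\kappa)\,\mathbb E[\chi\,\Pi\widehat\psi(\xi_i)]+o(1)$. Compare this with the case $\kappa=1$. We find that, under the limit law, $t_l/t_{l-1}$ is uniform and independent of $w$ and the earlier slow variables jointly. So (6.4) has probability zero, and the claim follows.

**Step 3: comparison of the histories.** Consider the following event, depending on $\delta,L>0$:

- all stages last longer than $\delta$;
- during each stage of the point history, all pairs remain at distance greater than $\delta$, except the pair just created;
- $H\le L^2$, and the two-body trajectory of each $W_{\theta_l}$ is regular, with its passage beginning after time $-L$.

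By (6.3), the portmanteau theorem and Step 1, the lower limit of its probability as $\varepsilon\to0$ tends to $1$ as $\delta\to0$ and $L\to\infty$.

On this event, and for small $\varepsilon$, induction on $l$ gives the following description of the true history. The $l$-th contact state is $W_{\theta_l}$. The only impacts are those of each newly created pair, which completes its passage within a time $\varepsilon L$ and then separates. Outside intervals of length $\varepsilon(L+1)$ around the times $t_l$, the $\mathcal V$-components of the two histories coincide exactly, by the definition of $\xi^\flat$ and $\bar\xi^\flat$. The positions differ by at most $C_{n,L}\,\varepsilon$.

The two integrands thus have the same factors $B$. By (4.2) and the uniform continuity of $f_0$, their difference tends to zero on this event. ∎

### 6.3. Averaging over the Rotation

Define $G_1(t)=S_t\Pi f_0$ and

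$$
G_k(t)=\sum_{a+b=k}\int_0^tS_{t-\tau}\,Q(G_a,G_b)(\tau)\,d\tau .\tag{6.5}
$$

For fixed $k$ and on bounded time intervals, the functions $G_k^\varepsilon$ are bounded by a fixed Gaussian in $(x,\xi)$. They are also equicontinuous in $x$, uniformly in the other variables and in $\varepsilon$. Both facts follow from their expression by point histories. Since $Q=\Pi\widetilde Q$ on invariant functions, the $G_k$ have the same properties.

**Proposition 6.3.** *For every $k$, $t$ and $x$, we have $\Pi G_k^\varepsilon(t,x,\cdot)\rightharpoonup G_k(t,x,\cdot)$ weakly in $L^1(\mathcal V)$. If $f_0$ is invariant, then $G_k^\varepsilon(t,x,\cdot)\to G_k(t,x,\cdot)$ strongly in $L^1(\mathcal V)$.*

*Proof.* The case $k=1$ is immediate, and we argue by induction. Fix $x$ and $a+b=k$, and set $\Gamma^\varepsilon(\tau)=G_a^\varepsilon(\tau,x,\cdot)\otimes G_b^\varepsilon(\tau,x,\cdot)$. For fixed $\theta>0$, equation (6.2) and equicontinuity give

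$$
\Gamma^\varepsilon(\tau+\varepsilon\theta)-\Gamma^\varepsilon(\tau)\circ(\Psi_{-\theta}\times\Psi_{-\theta})\to0
$$

uniformly. So every weak limit of $\Gamma^\varepsilon$ in $L^2((0,t)\times\mathcal V^2)$ is unchanged by the product flow. By Lemma 2.1, it is also the weak limit of $\Pi G_a^\varepsilon\otimes\Pi G_b^\varepsilon$. This is $G_a\otimes G_b$, by the induction hypothesis.

The non-singularity in Lemma 3.4 and the Gaussian bounds now give, for each $x$,

$$
\widetilde Q(G_a^\varepsilon,G_b^\varepsilon)\rightharpoonup\widetilde Q(G_a,G_b)\quad\text{weakly in }L^1((0,t)\times\mathcal V).
$$

Applying $\Pi$ to (6.2), we have

$$
\Pi G_k^\varepsilon(t,x,\xi)=\sum_{a+b=k}\int_0^t\Pi\widetilde Q(G_a^\varepsilon,G_b^\varepsilon)\big(\tau,x-(t-\tau)v,\xi\big)\,d\tau .
$$

By equicontinuity, we may replace $x-(t-\tau)v$ by a function of $(\tau,v)$ taking finitely many values, with a uniformly small error. We can then pass to the limit. Lemma 3.4 identifies the limit as (6.5).

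If $f_0$ is invariant, the induction hypothesis and Lemma 3.4 give strong convergence of $\widetilde Q(G_a^\varepsilon,G_b^\varepsilon)$. By the same approximation, we may replace it in (6.2) by $\widetilde Q(G_a,G_b)$. Finally, for any $h\in L^1((0,t)\times\mathcal V)$,

$$
\int_0^th(\tau)\circ\Psi_{-(t-\tau)/\varepsilon}\,d\tau\to\int_0^t\Pi h(\tau)\,d\tau\quad\text{in }L^1(\mathcal V).
$$

For step functions of $\tau$ this is the mean ergodic theorem, and the general case follows by density. Take $h(\tau,\xi)=\widetilde Q(G_a,G_b)(\tau,x-(t-\tau)v,\xi)$ to conclude. ∎

### 6.4. Proof of Theorem 4.1

By Propositions 6.2 and 6.3,

$$
F_{s,n}^\varepsilon(t)\longrightarrow\sum_{k_1+\dots+k_s=s+n}G_{k_1}(t)\otimes\dots\otimes G_{k_s}(t).\tag{6.6}
$$

The convergence holds against bounded invariant functions, and in $L^1$ if $f_0$ is invariant.

Pass to the limit in (5.3) with the invariant test functions $\chi(x)e^{\beta|\xi|^2/4}\mathbf 1_{|\xi|\le L}\operatorname{sign}G_k(t)$, where $\chi\ge0$ is bounded. Letting $L\to\infty$, we obtain by duality

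$$
\sup_{t<t_*}\|G_k(t)\|_{\beta/4}\le Ck^{1+d/2}\,2^{-k}.
$$

So $f=\sum_kG_k$ converges in this norm. By (3.3) and (6.5), it is a solution of (1.2) with datum $\Pi f_0$.

The bound (5.2) allows us to sum (6.6) over $n$, which proves assertions 1 and 3. Assertion 1 shows that $f\ge0$. The second moment of $\mu^{-1}\sum_i\varphi(z_i(t))$ is $\int(\varphi\otimes\varphi)F_2^\varepsilon+\mu^{-1}\int\varphi^2F_1^\varepsilon$, so assertion 2 follows as well.

For uniqueness, let $D(t)$ be the $L^1$ distance between two solutions with the same datum. Use (3.3), and split the integral of their difference at $|\xi|=L$. The bound in $\|\cdot\|_\eta$ gives

$$
D(t)\le C\int_0^t\inf_{L\ge1}\big(LD(\tau)+e^{-L}\big)\,d\tau .
$$

The integrand is at most $C D(1+\log_+(1/D))$, so $D=0$ by Osgood's lemma. ∎

## 7. Failure of the Boltzmann–Curtiss Equation

We compare the two rates of production of translational energy,

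$$
q(\Theta)=\int|v|^2Q(M_\Theta,M_\Theta)\,d\xi,\qquad q_{\mathrm C}(\Theta)=\int|v|^2Q_{\mathrm C}(M_\Theta,M_\Theta)\,d\xi .
$$

Some authors write $B_+$ in both terms of $Q_{\mathrm C}$. This does not change $q_{\mathrm C}$, since $B$ is odd under reversal of all velocities.

**Proposition 7.1.** *The functions $q$ and $q_{\mathrm C}$ are real-analytic on $(0,\infty)$. As $\Theta\to0$, we have $q(\Theta)=O(\sqrt\Theta)$, while $q_{\mathrm C}(\Theta)$ tends to a limit which is positive unless $\mathsf P$ is a ball centred at the origin.*

*Proof.* In (3.2), and in the formula

$$
q_{\mathrm C}(\Theta)=\int B_-\,M_\Theta(\xi)M_\Theta(\bar\xi)\,\big(|v'|^2-|v|^2\big)\,de\,d\xi\,d\bar\xi,
$$

the Gaussians are integrated against kernels of polynomial growth which do not depend on $\Theta$. This gives analyticity. By (3.2) and conservation of energy, for $\Theta\le1$,

$$
|q(\Theta)|\le C\int|u|\,\big(|\xi|^2+|\bar\xi|^2\big)M_\Theta(\xi)M_\Theta(\bar\xi)\,d\xi\,d\bar\xi\le C\sqrt\Theta .
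$$

In $q_{\mathrm C}$, rescale $v$ and $\bar v$ by $\sqrt\Theta$. By (2.1) and dominated convergence, $q_{\mathrm C}(\Theta)$ tends to a positive multiple of

$$
\int\frac{|N_0|^2}{|N|^4}\,\big(N_1\cdot\Omega+N_2\cdot\bar\Omega\big)_-^3\;e^{-(|\Omega|^2+|\bar\Omega|^2)/2}\,de\,dR\,d\bar R\,d\Omega\,d\bar\Omega .
$$

Since $N_0\ne0$, this vanishes only if $N_1=N_2=0$ almost everywhere. In that case the Lipschitz function $\rho$ does not depend on $R$ or $\bar R$, and neither does the set $R\mathsf P-\bar R\mathsf P$. Varying $R$ alone shows that the support function of $\mathsf P$ is constant on the unit sphere. So the convex hull of $\mathsf P$ is a ball centred at the origin. Its extreme points belong to $\mathsf P$, and $\mathsf P$ is star-shaped, so $\mathsf P$ is that ball. ∎

The mechanism is simple. In the gas, two particles must travel towards each other before they can collide, so encounters are rare when $\Theta$ is small, however fast the particles spin. The Curtiss operator assumes that independent particles are always available at contact, and lets spin alone produce collisions.

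*Proof of Theorem 4.2.* By Proposition 7.1, the zeros of $q-q_{\mathrm C}$ have no accumulation point in $[0,\infty)$. Fix $\Theta$ with $q(\Theta)\ne q_{\mathrm C}(\Theta)$.

The datum $f_0$ is invariant and satisfies (4.1) for some $A$ and $\beta$. By Theorem 4.1, and by the uniform integrability supplied by (5.3),

$$
\int|v|^2F_1^\varepsilon(t)\to\int|v|^2f(t)\qquad\text{for small }t.
$$

Since $S_t^\varepsilon f_0=S_tf_0$, the integral equations show that $f(t)$ and $h^\varepsilon(t)$ tend to $f_0$ in $L^1$ as $t\to0$, uniformly in $\varepsilon$. By the bounds in $\|\cdot\|_\eta$, this convergence also holds with any polynomial weight in $\xi$. Both $S_t$ and $S^\varepsilon_t$ preserve the integral against $|v|^2$. Therefore

$$
\int|v|^2\big(f(t)-h^\varepsilon(t)\big)\,dz=t\,\big(q(\Theta)-q_{\mathrm C}(\Theta)\big)\int\alpha^2\,dx+o(t),
$$

uniformly in $\varepsilon$. This proves the inequality. The argument for the averaged equation is identical, because $|v|^2$ is invariant. ∎
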